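\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Pic}{\mathrm{Pic}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ov}{\overline}
\begin{document}
\title{On locally trivial zero-cycles on rational surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle \setcounter{section}{-1}

\section{Introduction}

Let $X$ be a rational surface over a number field $k$, that is, a smooth
projective surface such that $\ov X=X\otimes_k\ov k$ is rational. Let
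$A_0(X)$ be the Chow group of zero-cycles of degree $0$, and let $S$ be the
torus with character group $\Pic\ov X$. Bloch \cite{bloch} defined a
homomorphism
$$\Phi:A_0(X)\rightarrow H^1(k,S),$$
and Colliot-Th\'el\`ene \cite{ct} proved that it is injective, over $k$ and over
each completion $k_v$. Thus $\Phi$ embeds the group
$$\Sha\,A_0(X):=\Ker\big(A_0(X)\rightarrow \textstyle\bigoplus_v A_0(X_{k_v})\big)$$
into the finite group $\Sha^1(k,S)$ of classes in $H^1(k,S)$ which vanish at all
places. In 1981, Colliot-Th\'el\`ene and Sansuc \cite[Conjecture A]{cts}
conjectured that this embedding is an isomorphism, and that there is an exact
sequence
\begin{equation}\label{conjA}
0\rightarrow \Sha^1(k,S)\rightarrow A_0(X)\rightarrow \bigoplus_v A_0(X_{k_v})
\rightarrow \Hom(H^1(k,\Pic\ov X),\Q/\Z).
\end{equation}

This is an arithmetic form of the integral Hodge conjecture for $1$-cycles on
uniruled threefolds. Indeed, if $k$ is replaced by the function field of a complex
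curve, then $X$ is the generic fibre of such a threefold, zero-cycles on $X$ are
horizontal $1$-cycles, and Voisin's theorem \cite{voisin} provides a cycle in each
cohomology class which allows one. Her question on $1$-cycles on rationally
connected varieties of higher dimension has now been answered by Hu and Wu \cite{huwu}
and by Tian and Xu \cite{tianxu}. Over a finite field, and away from the
characteristic, the corresponding integral Tate conjecture was proved by Parimala and Suresh
\cite{ps} for fibrations in conic bundle surfaces and by Tian \cite{tian} for all fibrations in rational surfaces
(see \cite[8.4]{ctk} for the relation with (\ref{conjA})).

The arguments of Voisin and Tian deform subvarieties of the threefold, and no such deformations are
available over a number field. There the main result is due to Salberger \cite{salberger}:

\begin{theo}\label{salb} The sequence (\ref{conjA}) exists and is exact if $X$ is a
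conic bundle over $\PP^1_k$.
\end{theo}

A minimal rational surface which is not a conic bundle is a del Pezzo surface
\cite{isk}. In degree $\geq5$ the group $H^1(k,S)$ vanishes, and a surface of degree $4$
with a rational point is birational to a conic bundle. The fibration method,
even in the general form given by Harpaz and Wittenberg \cite{hw}, does not apply directly to the
remaining surfaces, and we know of no general result in the literature for them. We prove
here the first half of the conjecture for all rational surfaces:

\begin{theo}\label{main} Let $X$ be a rational surface over a number field $k$. Then $\Phi$ induces an
isomorphism
$$\Sha\,A_0(X)\cong\Sha^1(k,S).$$
\end{theo}

\begin{rema}{\rm The theorem is unconditional. It assumes neither a point on $X$ nor
the finiteness of Tate-Shafarevich groups of abelian varieties. We do not prove the second half of the
conjecture, namely the exactness of (\ref{conjA}) at $\bigoplus_vA_0(X_{k_v})$.}
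\end{rema}

The failure of the local-global principle for rational equivalence is thus given by a finite computation:

\begin{coro}\label{coro} Let $L/k$ be a finite Galois extension which splits $\Pic\ov X$, with
group $G$ and decomposition groups $G_v$. Then
$$\Sha\,A_0(X)\cong \mathrm{Coker}\,\big(\textstyle\bigoplus_vH_1(G_v,\Pic\ov X)\rightarrow H_1(G,\Pic\ov X)\big).$$
\end{coro}
Indeed, $\Pic\ov X$ is self-dual, and for any $G$-lattice $\Lambda$ the Tate-Nakayama theorem gives a
functorial exact sequence
\begin{equation}\label{TN}
\bigoplus_vH_1(G_v,\Lambda)\rightarrow H_1(G,\Lambda)\rightarrow\Sha^1(k,\Lambda\otimes\Gm)\rightarrow0.
\end{equation}
\cqfd

For example, there are minimal del Pezzo surfaces of degree $1$ with $A_0(X)\cong(\Z/3)^2$ and
$A_0(X_{k_v})=0$ for all $v$ (Remark \ref{example}).

To prove Theorem \ref{main} we have to construct zero-cycles. We parameterize zero-cycles on $X$ by
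iterated Severi-Brauer fibrations $V$, to which the fibration method does apply. The problem
becomes geometric: the curve classes of $V$ must account for enough of the Galois module of curve classes of $X$.
Section \ref{sec1} gives this criterion, together with the tools for building $V$. In section
\ref{sec2}, we verify it for most surfaces, using the Picard variety of a linear system of curves on $X$.
The remaining case needs in addition a family of conics in that Picard variety,
and is treated in section \ref{sec3}. A lemma on the lattice $E_8$ is proved in the appendix.

\section{A criterion in terms of curve classes\label{sec1}}

Let $\Gamma=\mathrm{Gal}(\ov k/k)$, and let $\Gamma_K$ be the subgroup fixing a finite extension $K$.
A {\it variety} is smooth, quasi-projective and geometrically integral. Lattices carry a continuous action of
$\Gamma$, and maps between them are equivariant. A {\it permutation} lattice is one with a basis permuted by $\Gamma$.
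For a variety $Z$ we put
$$N(Z)=\Hom(\Pic\ov Z,\Z).$$
If $U\subset Z$ is a dense open set, then $N(U)\subset N(Z)$, with equality when the complement has codimension $\geq2$.
A {\it correspondence} $c$ from $V$ to $Z$ is a diagram $V\leftarrow W\rightarrow Z$ with $W$ finite and flat over $V$. Pull-back
followed by the norm defines $c^*:\Pic\ov Z\rightarrow\Pic\ov V$, and dually $c_*:N(V)\rightarrow N(Z)$.

For $Z$ projective and geometrically rational, the map $\Phi$ is defined as follows (see \cite{cts}, \cite{desc}). Given a zero-cycle $z$ of degree $0$,
present $\Pic\ov Z$ by the divisors which avoid $z$, and evaluate at $z$ the functions giving the relations. The result is a class
$$\Phi(z)\in\mathrm{Ext}^1_\Gamma(\Pic\ov Z,\ov k^*)=H^1(k,N(Z)\otimes\Gm).$$
This construction commutes with correspondences and with corestriction. Up to sign, $\Phi(z)$ is the value at $z$ of any universal torsor on $Z$.

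We call {\it tower} a variety birational to the last term of a sequence of dominant maps
$$V_r\rightarrow\ldots\rightarrow V_1\rightarrow V_0=\mathrm{Spec}\,k$$
whose generic fibres are products of Weil restrictions of Severi-Brauer varieties. Towers are geometrically rational.
A map of lattices $\varphi:\Lambda\rightarrow N(Z)$ is {\it elementary} if $\varphi=c_*\psi$, for a tower $V$, a correspondence $c$ from $V$ to $Z$, and a map
$\psi:\Lambda\rightarrow N(V)$. Taking products of towers, we see that elementary maps form a group. They remain elementary after composition
with a map of lattices on one side, or with a correspondence on the other.

\begin{prop}\label{criterion} Let $X$ be a rational surface, $G$ a finite quotient of $\Gamma$, and $\varphi:\Lambda\rightarrow N(X)$ a map of $G$-lattices.
Assume there is a map of $G$-lattices $\rho:\widetilde\Lambda\rightarrow\Lambda$ which is surjective on $H_1(G,\cdot)$, and such that $\varphi\rho$ is
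elementary. Then $\varphi$ sends $\Sha^1(k,\Lambda\otimes\Gm)$ into $\Phi(A_0(X))$.
\end{prop}

The arithmetic input concerns the local-global conjecture (E) for zero-cycles, stated in the introduction of \cite{hw}. Its only consequence that we need is this:
a projective variety which satisfies (E), has points over all completions, and has constant Brauer group, has a zero-cycle of degree $1$.

\begin{theo}\label{HW} (Harpaz-Wittenberg \cite{hw}, Liang \cite{liang}) A projective, geometrically rationally connected variety $Y$ over a number field $k$
satisfies (E) in each of the following cases.

a) $Y$ is birational to a torsor under a $k$-torus.

b) $Y$ has a dominant morphism to a $k$-rational variety, with rationally connected geometric generic fibre, and the fibres over the closed points of a dense open set satisfy (E).

c) $Y_K$ satisfies (E) for every finite extension $K/k$ over which $Y$ has an adelic point.
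\end{theo}
(Case c) is \cite[Theorem 8.3]{hw} for the projection $Y\times\PP^1\rightarrow\PP^1$, since the hypothesis made there on a closed fibre only concerns its adelic points.
This argument goes back to \cite{liang}.)

\medskip
\noindent{\bf Proof of Proposition \ref{criterion}.} We show first, by induction on $r$, that a smooth projective model $Y$ of a torus torsor over a tower
satisfies (E). For $r=0$ this is a). For $r>0$, the general closed fibres of $Y\rightarrow V_1$ satisfy (E) by induction. If $Y$ has an adelic point over $K$, then
$V_1$ is $K$-rational, by the Hasse principle for Severi-Brauer varieties. So $Y_K$ satisfies (E) by b), and $Y$ does by c).

Write $\varphi\rho=c_*\psi$ with $\psi:\widetilde\Lambda\rightarrow N(V)$. We may assume that $V$ has a rational point $v_0$. To see this, multiply $V$ by
$\mathbb{A}^2$, taken as first stage of the tower. The variety $V^{(n)}$ of reduced effective zero-cycles of degree $n$ on $V$ is then a tower, and has a rational point for suitable
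$n$. (Symmetric powers of affine spaces are rational \cite{mattuck}.) The pull-back
$$\Pic\ov V^{(n)}\rightarrow(\Pic\ov V^n)^{\mathfrak S_n}=\Pic\ov V$$
is a retraction of the map induced by the tautological correspondence. So $\psi$ lifts to $N(V^{(n)})$.

Let $V^c$ be a smooth compactification of $V$. After normalization, $c$ extends to the complement of a subset of codimension $\geq2$ in $V^c$.
By (\ref{TN}), any $a\in\Sha^1(k,\Lambda\otimes\Gm)$ lifts to some $\tilde a\in\Sha^1(k,\widetilde\Lambda\otimes\Gm)$. Let $\mathcal T\rightarrow V^c$ be
the universal torsor whose fibre at $v_0$ has class $\psi(\tilde a)$. This fibre has points over all completions, and a smooth compactification of $\mathcal T$ has constant Brauer
group \cite[2.1]{desc}. Hence $\mathcal T$ has a zero-cycle of degree $1$, which we can move to lie over $V$. If $z$ is its image in $V$, we get
$\Phi(z-v_0)=\pm\psi(\tilde a)$, and therefore $\Phi(c_*(z-v_0))=\pm\varphi(a)$. \cqfd

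Elementary maps will be produced by the next two Propositions.

\begin{prop}\label{lift} Let $f:Y\rightarrow Z$ be a morphism of projective varieties, whose generic fibre is a Severi-Brauer variety of positive dimension, split over $\ov k(Z)$.
Let $\varphi:\Lambda\rightarrow N(Y)$ be a map of lattices. If $f_*\varphi$ is elementary, then so is $\varphi$.
\end{prop}

\begin{prop}\label{perm} Let $Z$ be a projective, geometrically rational variety of dimension $\geq2$. Then any map from a permutation lattice to $N(Z)$ is elementary.
\end{prop}

For the first one, we need to put correspondences in general position. As in Salberger's method, this is done by moving zero-cycles in linear systems on curves.

\begin{lemm}\label{moving} Let $Z$ be a projective variety and $\Theta\subset Z$ a hypersurface. Any elementary map to $N(Z)$ can be written $c_*\psi$, with
$c=(V\leftarrow W\rightarrow Z)$ and $V$ a tower, where $W$ is geometrically integral and dominates $Z$, and the inverse image $W_\Theta$ of $\Theta$ satisfies:

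a) $W\rightarrow Z$ is smooth along $W_\Theta$, and its fibres over all points of $\Theta$ are non-empty and geometrically integral;

b) a geometric fibre of $W\rightarrow V$ which meets $W_\Theta$ is reduced, and meets $W_\Theta$ in one point.
\end{lemm}
{\bf Proof.} Start from any $(V,W,\psi)$. We are free to remove subsets of codimension $\geq2$ from $V$. So, normalizing the components of $W$ and repeating them according to
their multiplicities, we may assume that $W$ is smooth, with curvilinear fibres $W_v$. Replacing $Z$ by its product with a projective space, we may also assume that
$W$ is embedded in $V\times Z$ and that $d=\dim Z\geq2$.

Fix a sufficiently ample line bundle $A$ on $Z$. Consider the vector bundle over $V$ of $(d-1)$-tuples of sections of $A$ vanishing on $W_v$, and its open set $V_1$
of tuples which define a curve, smooth along $W_v$. The complement has codimension $\geq2$. Indeed, singularity at a reduced point of $W_v$ is a condition of codimension $2$,
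while singularity at a non-reduced point has codimension $1$ and only occurs over a divisor of $V$.

On the family of curves $\mathcal C\rightarrow V_1$, the scheme $W$ defines a relative Cartier divisor. Put
$\mathcal L=\mathcal O_{\mathcal C}(W)\otimes A^b$, with $b$ so large that $\mathcal L$ is very ample and non-special on the fibres. In the vector bundle over $V_1$ of sections of $\mathcal L$, let $V_2$
be the open set of sections which vanish on no component of the curve. Its complement again has codimension $\geq2$. So $V_2$ is a tower with $N(V_2)=N(V)$, and the
universal zero scheme $W_2$ is a correspondence $c_2$ from $V_2$ to $Z$. For $\mathcal M\in\Pic\ov Z$, the bilinearity of Deligne's pairing gives
$$c_2^*\mathcal M=\langle\mathcal L,\mathcal M\rangle=c^*\mathcal M\otimes\langle A,\mathcal M\rangle^b.$$
The last factor is trivial, because it is pulled back from an open set of the vector space of all tuples. Hence $c_{2*}=c_*$.

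Let $W_2'\subset W_2$ be the dense open set where the zero $z$ of the section does not belong to $W_v$. It is open in an iterated vector bundle over $(V\times Z)\setminus W$.
So it is smooth over $Z$, with geometrically integral fibres, and $W_2$ is geometrically integral and dominates $Z$. By performing the construction twice, we may thus assume that $W$ itself is
integral and dominates $Z$. Then $W_2\setminus W_2'$ meets the inverse image of $\Theta$ in codimension $\geq2$.

Finally, let $z$ be any geometric point of $\Theta$. For general $v$, the set $W_v$ avoids $\Theta$, and a general curve of the family through $W_v$ and $z$ is smooth and meets
$\Theta$ in a finite set. A general section of $\mathcal L$ vanishing at $z$ then has simple zeros, and no other zero on $\Theta$. Therefore a) and b) hold after removing from $V_2$ a closed subset of
codimension $\geq2$. \cqfd

\noindent{\bf Proof of Proposition \ref{lift}.} Choose a hypersurface $\Theta$ outside which $f$ is smooth, and write $f_*\varphi=c_*\psi$ as in Lemma \ref{moving}. Consider the Weil restriction
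$$f':V'=R_{W/V}(W\times_ZY)\rightarrow V,$$
with the correspondence $c'=(V'\leftarrow W\times_VV'\rightarrow Y)$. By b), $W_\Theta$ maps isomorphically to a divisor $\Delta\subset V$. Outside $\Delta$, the map $f'$ is smooth with geometrically
integral fibres. \'Etale locally near a point of $\Delta$, the scheme $W$ is a union of copies of $V$, and $V'$ is the fibre product of the corresponding pull-backs of $Y$.
One of these is a pull-back by a smooth map $V\rightarrow Z$, and the others are smooth over $V$ with geometrically integral fibres.

It follows that $V'$ is a variety, hence a tower. Moreover, by a), the map $f'^{-1}(\Delta)\rightarrow f^{-1}(\Theta)$ is smooth and surjective, with geometrically integral fibres. So the prime divisors of
$\ov V'$ over $\Delta$ correspond bijectively to those of $\ov Y$ over $\Theta$, compatibly with pull-back from $\ov V$ and $\ov Z$.

Restriction to the generic fibre gives an exact sequence
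\begin{equation}\label{relpic}
0\rightarrow \mathrm{Div}_\Theta(\ov Y)/f^*\mathrm{Div}_\Theta(\ov Z)\rightarrow\Pic\ov Y/f^*\Pic\ov Z\rightarrow\Z\rightarrow0,
\end{equation}
where $\mathrm{Div}_\Theta$ denotes divisors supported over $\Theta$. There is a similar sequence for $f'$. Indeed, its generic fibre is the Weil restriction of a projective space along the field extension
$\ov k(W)/\ov k(V)$, and the Picard group of this fibre is generated by the norm of $\mathcal O(1)$. The map $c'^*$ identifies the two sequences. As $f^*$ and $f'^*$ are injective, we conclude that
$$N(V')=N(V)\times_{N(Z)}N(Y).$$
The pair $(\psi,\varphi)$ thus defines $\psi':\Lambda\rightarrow N(V')$ with $c'_*\psi'=\varphi$. \cqfd

Proposition \ref{perm} rests on two Lemmas, both of which will be used again in section \ref{sec3}.

\begin{lemm}\label{family} Let $Z$ be a variety, $K/k$ a finite extension, and $B$ a variety over $K$ with a morphism $\PP^1\times B\rightarrow Z$. Let $\lambda\in N(Z)$ be the class of these curves.
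Then the map $\Z[\Gamma/\Gamma_K]\rightarrow N(Z)$ sending $1$ to $\lambda$ is elementary.
\end{lemm}
{\bf Proof.} Assume first $K=k$. Shrink $B$ so that it is finite and \'etale over an open set $U$ of an affine space. The tower $V=R_{B/U}(\PP^1\times B)$ has a natural correspondence $c$ to $Z$.
As $\ov B$ is integral, the generic fibre of $\ov V\rightarrow\ov U$ has Picard group $\Z$. Restriction to it is an invariant element $\psi\in N(V)$, and $c_*\psi=\lambda$.
In general, construct $V$ over $K$ and take $R_{K/k}V$. \cqfd

Let now $Z$ be as in Proposition \ref{perm}. Blowing up the conjugates of the base ideal of a birational map to $\PP^d$, and resolving, we get a birational morphism $Z'\rightarrow Z$ over $k$ such that $\ov Z'$ has a birational
morphism to $\PP^d$. As $N(Z')\rightarrow N(Z)$ has an equivariant section, we may replace $Z$ by $Z'$. So we assume that there is a birational morphism $\pi:\ov Z\rightarrow\PP^d$.

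Let $z_0$ be the generic point of $Z$, seen as a point with values in $k(Z)$, and work over an algebraic closure of $k(Z)$. Consider the one-pointed stable maps of genus $0$ which send the marked point to $z_0$ and
such that $T_Z$ is nef on each component. They form a smooth stack, in which maps from $\PP^1$ are dense (we refer to \cite[Chapter II]{kollar} for the deformation theory).
Let $\mathcal S$ be the set of its connected components. Gluing two maps along a contracted three-pointed line makes $\mathcal S$ a commutative semigroup, with an additive class map
$s\mapsto[s]\in N(Z)$. The Galois group of $k(Z)$ acts on $\mathcal S$ with finite orbits. We say that $s$ is {\it defined over} $K$ if it is fixed by the Galois group of $K(Z)$.

Part a) below is a form of the integral Hodge conjecture for $1$-cycles on rational varieties \cite{sv}. Part b) is an elementary genus $0$ analogue of the theorem of Koll\'ar and Tian \cite{kt} on algebraic equivalence.

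\begin{lemm}\label{semigroup} a) The classes $[s]$ generate $N(Z)$.

b) If $[s]=[s']$, then $s+u=s'+u$ for some $u$ defined over $k$.

c) A class fixed by $\Gamma_K$ can be written $[s]-[s']$ with $s,\,s'$ defined over $K$.
\end{lemm}
{\bf Proof.} Let $E_i$ be the exceptional divisors of $\pi$, and $E_i^0$ the part of $E_i$ where $\bigcup E_j$ is smooth. The base ideal of $\pi^{-1}$ pulls back to $\mathcal O(-\sum b_iE_i)$.
A class in $N(Z)$ is given by its degree $\delta$ in $\PP^d$ and its degrees $n_i$ on the $E_i$.

Fix integers $n_i\geq0$ and $\nu>\max b_i+1$. Let $J$ parameterize collections of distinct points of $\PP^1\setminus\{0\}$, with $n_i$ points of type $i$, each of them carrying a $\nu$-jet of map to $Z$,
centered on $E_i^0$ and transverse to it. Then $J$ is irreducible. Let $I$ parameterize a point of $J$ together with a map $g:\PP^1\rightarrow\PP^d$ of degree $\delta$, such that $g(0)=\pi(z_0)$, the map $g$ has
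the images of the given jets, and $g$ meets the base locus of $\pi^{-1}$ at no other point. For large $\delta$, the first two conditions are linear and independent, and the last one is open. It holds for general $g$, because the base locus has codimension $\geq2$.
So $I$ is non-empty and irreducible. The lifts $\pi^{-1}g$ form a family over $I$. It consists exactly of the maps $(\PP^1,0)\rightarrow(Z,z_0)$ of class $(\delta,(n_i))$ which meet each $E_i$ transversally
and only along $E_i^0$.

For large $\delta$ these curves pass through a general point, so the general one is very free. This proves a). Let $u_0\in\mathcal S$ be the component of the lines through $\pi(z_0)$; it has degree $0$ on the $E_i$.
For $m\geq1$, the general members of $s+mu_0$ and $s'+mu_0$ are very free, hence meet the $E_i$ as above. If $[s]=[s']$ and $m$ is large, they belong to the same irreducible family $I$, so that
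$s+mu_0=s'+mu_0$. Taking for $u$ the sum of the conjugates of $mu_0$ gives b).

For c), write the class as $[s]-[s']$ and add to both terms the other conjugates of $s'$. Then $s'$ is defined over $k$ and the conjugates of $s$ over $K$ have the same class. We conclude by b). \cqfd

\noindent{\bf Proof of Proposition \ref{perm}.} If $s$ is defined over $K$, the maps from $\PP^1$ which belong to $s$ form a geometrically integral variety over $K(Z)$. It spreads out to a variety $B$ over $K$.
So the result follows from Lemma \ref{semigroup} c) and Lemma \ref{family}. \cqfd

\section{Proof of Theorem \ref{main} when no pair of roots is preserved\label{sec2}}

Since $\Phi$ is injective over $k$ and over the $k_v$, we must show that $\Sha^1(k,S)\subset\Phi(A_0(X))$. This is a birational statement, so we may assume that $X$ is minimal. If $X$ is a conic bundle
over a conic, it is a tower, and Proposition \ref{criterion} applies to the identity of $N(X)$. Otherwise $X$ is a del Pezzo surface, of degree $e$ say. If $e\geq8$, then $N(X)$ is a permutation lattice and $H^1(k,S)=0$.
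If $e\leq7$, then $\Gamma$ acts through a subgroup $G=\mathrm{Gal}(L/k)$ of $W(E_{9-e})\subset W(E_8)$, and
$$N(X)\oplus\Z^{e-1}\cong\Lambda\oplus\Z,$$
where from now on $\Lambda$ is the root lattice $E_8$. The resulting map $\varphi_0:\Lambda\rightarrow N(X)$ induces an isomorphism on $\Sha^1$. We treat one prime $p$ at a time. By restriction and corestriction, we may assume that
$G$ is a non-trivial $p$-group.

Let us say that $G$ {\it preserves a pair of roots} if $p=2$ and $G$ stabilizes a set $\{\pm r_1,\pm r_2\}$, where $r_1,\,r_2$ are orthogonal roots.
The constructions of this section hold in all cases, but they complete the proof only when no such pair exists.

Consider the following property of a map $j:\Lambda'\rightarrow\Lambda_1$ of $G$-lattices.

\medskip
(H) {\it Let $H\subset G$ be a subgroup, and $H'\subset H$ a normal subgroup with $H/H'$ cyclic of order $m$, generated by $\sigma$. If $\lambda\in\Lambda'$ is fixed by $H'$ and $\sum_{i=0}^{m-1}\sigma^i\lambda=0$, then
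$j(\lambda)=\epsilon-\sigma\epsilon$ for some $\epsilon\in\Lambda_1$ fixed by $H'$.}

\begin{prop}\label{picard} There exist a morphism $f:Y\rightarrow M$ as in Proposition \ref{lift}, with $M$ geometrically rational, a correspondence $c$ from $Y$ to $X$, and a section $\iota$ of $c_*$, such that
$$f_*\iota:N(X)\rightarrow\Lambda_1:=N(M)^{\Gamma_L}$$
has property (H).
\end{prop}

Then $j:=f_*\iota\varphi_0:\Lambda\rightarrow\Lambda_1$ has property (H) as well. The following Lemma is proved in the appendix.

\begin{lemm}\label{E8} Let $G\subset W(E_8)$ be a $p$-group which preserves no pair of roots, and let $j:\Lambda\rightarrow\Lambda_1$ have property (H). Then $j_*H_1(G,\Lambda)$ is contained in the subgroup of $H_1(G,\Lambda_1)$
generated by the images of the groups $H_1(C,\Lambda_1)$, with $C\subset G$ cyclic.
\end{lemm}

These two statements imply Theorem \ref{main} when $G$ preserves no pair of roots. Indeed, $H_1(C,\Lambda_1)$ is a quotient of $\Lambda_1^C$, so each of its elements comes from a map
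$\Z[G/C]\rightarrow\Lambda_1$. We can therefore choose a permutation $G$-lattice $\Pi$ and a surjection $\Pi\rightarrow\Lambda_1$ whose image on $H_1$ contains $j_*H_1(G,\Lambda)$.
Let $\widetilde\Lambda=\Lambda\times_{\Lambda_1}\Pi$. The exact sequence
$$0\rightarrow\widetilde\Lambda\rightarrow\Lambda\oplus\Pi\rightarrow\Lambda_1\rightarrow0$$
shows that the projection $\rho:\widetilde\Lambda\rightarrow\Lambda$ is surjective on $H_1$. The map $j\rho$ factors through $\Pi$, so it is elementary by Proposition \ref{perm}. By Proposition \ref{lift}, $\iota\varphi_0\rho$ is elementary,
hence so is $\varphi_0\rho$. Thus Proposition \ref{criterion} applies. \cqfd

\noindent{\bf Proof of Proposition \ref{picard}.} Let $q=|G|$. Let $X'$ be the blow-up of $X$ at a closed point whose residue field contains $L$, and let $E_\omega$, $\omega\in\Omega$, be the exceptional curves of $\ov X'$.
For a large integer $a$, consider the very ample class
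$$\beta=-qaK_X-\sum_{\omega\in\Omega} E_\omega.$$
Let $C$ be the generic curve of $|\beta|$, let $g$ be its genus, and put $n=g-1+q$. We take for $f:Y\rightarrow M$ a smooth projective model over $k$ of the Abel map
$$\mathrm{Sym}^nC\rightarrow\mathrm{Pic}^n_C.$$
Its generic fibre is a Severi-Brauer variety of dimension $q-1$. It is split over $\ov k(M)$, because $\beta\cdot E_\omega=1$.

For large $a$ we have $\dim|\beta|\geq g-1-K_{X'}\cdot\beta\geq n$. So $n$ general points of $C$ impose independent conditions on $|\beta|$, and $Y$ is birational to $X^{[n]}\times\PP^b$ for some $b$.
We choose $Y$ so that this birational map is a morphism, and we let $c$ be given by the universal subscheme. As $\Pic\ov X^{[n]}=\Pic\ov X\oplus\Z$ by \cite{fogarty}, we have
$$N(Y)=\iota N(X)\oplus\Pi_Y,$$
where $\Pi_Y=\Ker c_*$ is a permutation lattice. Since $\ov Y$ is rational, so is $\ov M\times\PP^{q-1}$. Multiplying $Y$ and $M$ by $\PP^{q-1}$ does not affect what follows, and makes $M$ geometrically rational.

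Only the class of $\lambda$ in a finite cohomology group matters in (H), so there are finitely many triples $(H,H',\lambda)$ to consider. Fix one, and let $K=L^H$, $K'=L^{H'}$. Since $\Omega$ maps equivariantly onto $G$, there is a
$\Gamma_{K'}$-stable subset $\Omega_0$ whose translates $\sigma^i\Omega_0$ partition $\Omega$. The two classes
$$\mu_0=-\frac{q}{m}aK_X-\sum_{\omega\in\Omega_0}E_\omega,\qquad\mu_1=\mu_0+\lambda$$
are fixed by $\Gamma_{K'}$ and satisfy $\sum_i\sigma^i\mu=\beta$. For large $a$ they have no base point, and their general members are smooth and irreducible. Let $\ell\in N(Y)$ be the class of a line in a general fibre of $f$.
When $C$ breaks into $m$ conjugate curves, so does $\ell$:

\begin{lemm}\label{vertical} For $\mu=\mu_0$ or $\mu_1$, there is a class $\ell_\mu\in N(Y)$, fixed by $\Gamma_{K'}$, such that $f_*\ell_\mu=0$ and $\sum_i\sigma^i\ell_\mu=\ell$, and such that $c_*\ell_\mu$ is the image of $\mu$ in $N(X)$.
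\end{lemm}

Granting this, $\iota\lambda-\ell_{\mu_1}+\ell_{\mu_0}$ belongs to $\Pi_Y$, is fixed by $\Gamma_{K'}$, and is killed by $\sum_i\sigma^i$. As $H^1(\Gamma_K,\Pi_Y)=0$, it has the form $\epsilon-\sigma\epsilon$ with
$\epsilon$ fixed by $\Gamma_{K'}$. Applying $f_*$ gives (H). \cqfd

\noindent{\bf Proof of Lemma \ref{vertical}.} The model for this argument is Artin's degeneration of a Severi-Brauer variety \cite{artin}; we only use the chain of lattices which underlies it.

Let $K_1$ be the function field of $R_{K'/K}|\mu|$. It is a regular extension of $K$, over which we have a nodal member $C_*$ of $|\beta|$. Its geometric components $C_i\in|\sigma^i\mu|$, $i\in\Z/m$, are smooth and
are permuted cyclically. Blow up the point $C_*$ in $|\beta|_{K_1}$, and let $R$ be the strict henselization of the local ring at the generic point of the exceptional divisor, with uniformizer $t$.
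The Galois group $\mathcal G$ of its residue field over the original one acts on $R$ and surjects onto $\Gamma_K$. As $\beta$ has no base point, the curve $C$ extends to a regular model $\mathcal C$ over $R$, with special fibre $C_*$.

For a line bundle $\mathcal L$ on this model, put $\mathcal L_i=\mathcal L(-C_0-\ldots-C_{i-1})$, so that $\mathcal L_{i+m}=t\mathcal L_i$. The conditions
\begin{equation}\label{multideg}
\chi(\mathcal L_{i}|_{C_i})=q/m\quad\mbox{for all }i
\end{equation}
determine a multidegree, of total degree $n$. The part of the Picard scheme of $\mathcal C/R$ with this multidegree is smooth with integral fibres. Let $\mathcal O$ be its local ring at the generic point of the special fibre.
This is a discrete valuation ring in the function field of $\mathrm{Pic}^n_C$ over $\mathrm{Frac}\,R$. As $\mathcal C$ has a section, there is a universal bundle $\mathcal L$ on $\mathcal C_{\mathcal O}$.
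The conjugate of (\ref{multideg}) by $\sigma$ is the multidegree of $\mathcal L_1$, and $\mathcal L_1=\mathcal L$ on the generic fibre. So $\mathcal G$ preserves $\mathcal O$. Up to a scalar, an element of $\mathcal G$ above $\sigma$ shifts by one step the chain of $\mathcal O$-lattices
$$\mathcal E_i=H^0(\mathcal C_{\mathcal O},\mathcal L_i),\qquad \mathcal E_{i+m}=t\mathcal E_i,$$
in the space $\mathcal E$ of sections of $\mathcal L$ on the generic fibre.

The bundles $\mathcal L_i|_{C_i}$ are generic of positive Euler characteristic, so they have $H^1=0$ and $H^0\neq0$. Hence $H^1(\mathcal L_i)=0$ and $\mathcal E_i\neq\mathcal E_{i+1}$ for all $i$.
It follows that the generic section of $\mathcal L_i$ vanishes on no component of $C_*$.

For a homogeneous rational function $P$ on $\mathcal E$, let $v_i(P)$ be its valuation at the generic element of $\mathcal E_i$. The projective space of lines in $\mathcal E$ is a base change of the generic fibre of $f$,
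so $v_i$ induces a valuation of $\ov k(Y)$, which has a centre on $\ov Y$. Represent a class in $\Pic\ov Y$ by a divisor $x$ which avoids these $m$ centres. Its restriction to the projective space is the divisor of a homogeneous function $P$, and we set
$$\ell_i\cdot x=v_{i+1}(P)-v_i(P).$$
This vanishes if $x$ is principal, since its equation is then a unit at the centres. It also vanishes if $x$ comes from $\ov M$, since $P$ is then constant. So $\ell_i\in N(Y)$ and $f_*\ell_i=0$.
The group $\Gamma_K$ permutes the $\ell_i$ as it permutes the $C_i$, and
$$\sum_i\ell_i\cdot x=\deg P=\ell\cdot x.$$

Finally, let $x=c^*D$, where $D$ is a general member of a very ample linear system on $\ov X$. Then $P(u)$ is the norm of the restriction of the section $u$ to $D\cap\mathcal C_{\mathcal O}$.
The generic section of $\mathcal L_i$ vanishes nowhere on this scheme. So $x$ avoids the centres and $v_i(P)=D\cdot(C_0+\ldots+C_{i-1})$. Thus $\ell_i\cdot c^*D=C_i\cdot D$, and we take $\ell_\mu=\ell_0$. \cqfd

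\section{The case where $G$ preserves a pair of roots\label{sec3}}

In this case, permutation lattices will be replaced by the Picard lattice of a conic bundle, and we need a refinement of Proposition \ref{perm}.
Let $\Sigma\rightarrow\PP^1$ be a conic bundle surface over $k$ with at least one singular fibre. We identify $N(\Sigma)$ with $\Pic\ov\Sigma$. The kernel of
$N(\Sigma)\rightarrow N(\PP^1)=\Z$ is generated by the components of the singular fibres.

\begin{prop}\label{conic} Let $Z$ be as in Proposition \ref{perm}, and let $\varphi:N(\Sigma)\rightarrow N(Z)$ be a map of lattices. Let $K_1,\ldots,K_r$ be finite extensions of $k$ such that, for each $i$, the map $\varphi$ factors
$\Gamma_{K_i}$-equivariantly through a permutation $\Gamma_{K_i}$-lattice. Let $\Pi=\bigoplus_i\Z[\Gamma/\Gamma_{K_i}]$, with its augmentation to $\Z$. Then the composite
$$N(\Sigma)\times_\Z\Pi\rightarrow N(\Sigma)\stackrel{\varphi}{\rightarrow}N(Z)$$
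is elementary.
\end{prop}

Let us first complete the proof of Theorem \ref{main}. We keep the map $j:\Lambda\rightarrow\Lambda_1\subset N(M)$ of section \ref{sec2}, and we assume that $G$ stabilizes $\{\pm r_1,\pm r_2\}$.
To these four roots $r$ we can attach $G$-equivariantly elements $\epsilon_r\in\Lambda_1$ with $j(r)=\epsilon_r-\epsilon_{-r}$. This follows from (H) if $-r\in Gr$. Otherwise we take $\epsilon_r=j(r)$ and
$\epsilon_{-r}=0$ along the orbit of $r$. The sum $\phi$ of the four $\epsilon_r$ is $G$-invariant, and
\begin{equation}\label{congr}
\phi\equiv j(r_1+r_2)\pmod{2\Lambda_1}.
\end{equation}
The class of $r_1+r_2$ modulo $2\Lambda$ is $G$-invariant. It contains sixteen vectors $\pm2x_i$ of norm $4$, where the $x_i$ are orthonormal, and for a suitable choice of signs
$$\Lambda=D_8+\Z\,\tfrac12(x_1+\ldots+x_8).$$
So $G$ acts on the $x_i$ by signed permutations, with an even number of sign changes.

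This action defines an \'etale $k$-algebra of degree $8$, together with a square class in it whose norm is a square. Represent the class by a generator of the algebra, with characteristic polynomial $h$.
Then $h$ is monic of even degree and $h(0)$ is a square, so the quaternion algebra $(t,h(t))$ is unramified at $0$ and $\infty$. The surface
$$y^2-tz^2=h(t)$$
therefore has a conic bundle model $\Sigma$ with exactly eight singular fibres, whose components $\ell_i^\pm$ are permuted by $\Gamma$ like the vectors $\pm x_i$.

Let $F$ be the class of a fibre. Orthogonal projection away from $F$ and $K_\Sigma$ gives a map $\mathrm{pr}:N(\Sigma)\rightarrow\Lambda\otimes\Q$, which sends $\ell_i^\pm$ to $\pm x_i$ and a section to a vector $\frac12\sum\pm x_i$.
Its image $D_8^*$ contains $\Lambda$ with index $2$. Checking on the $\ell_i^\pm$ and on one section, we see that for one of the two classes $\kappa=K_\Sigma$ or $K_\Sigma+F$, we have $\mathrm{pr}(D)\in\Lambda$ if and only if $\kappa\cdot D$ is even.
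By (\ref{congr}), the formula
$$\varphi(D)=j(\mathrm{pr}(D))+\tfrac12(\kappa\cdot D)\,\phi$$
then defines a map $\varphi:N(\Sigma)\rightarrow\Lambda_1$. As $\kappa\cdot F=-2$, the sublattice $\kappa^\perp$ is mapped by $\mathrm{pr}$ onto $\Lambda$, with kernel a trivial module $\Z$. On $\kappa^\perp$ we have $\varphi=j\circ\mathrm{pr}$.

Let $C\subset G$ be cyclic. A class of $N(\Sigma)$ killed by the norm of $C$ lies in $\kappa^\perp$. So by (H), $\varphi$ induces zero on $H^1(C',\cdot)$ for every $C'\subset C$.
Choose an extension $Q$ of a permutation $C$-lattice by $N(\Sigma)$ in which all the groups $H^1(C',N(\Sigma))$ die. Then $H^1(C',Q)=0$ for all $C'$, and $\varphi$ extends to $Q$.
By the theorem of Endo and Miyata \cite{em} for cyclic groups, such a lattice $Q$ is a direct summand of a permutation lattice. So Proposition \ref{conic} applies to $Z=M$, with the fields $L^C$ and
$\Pi=\bigoplus_C\Z[G/C]$.

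Put $\widetilde\Lambda=\kappa^\perp\times_\Z\Pi$, and let $\rho$ be the composite of the surjections $\widetilde\Lambda\rightarrow\kappa^\perp\rightarrow\Lambda$. Their kernels are $\Ker(\Pi\rightarrow\Z)$ and $\Z$.
Both have torsion-free coinvariants; for the first one, this is because $H_1(G,\Pi)\rightarrow H_1(G,\Z)$ is onto. Hence $\rho$ is surjective on $H_1$. The map $j\rho$ is elementary by Proposition \ref{conic}, so
$\varphi_0\rho$ is elementary by Proposition \ref{lift}. Theorem \ref{main} now follows from Proposition \ref{criterion}. \cqfd

\noindent{\bf Proof of Proposition \ref{conic}.} Over each $K_i$, we shall realize $\varphi$ by a family of combs whose handles are the fibres of $\Sigma$. The point is that all these families can be put in one
moduli space defined over $k$, which has irreducible fibres over the singular values of $\Sigma\rightarrow\PP^1$.

We modify $Z$ as before Lemma \ref{semigroup}. By Proposition \ref{perm}, we may add to $\varphi$ any map which factors through a permutation $\Gamma$-lattice.
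By assumption and Lemma \ref{semigroup} c), we can write over each $K_i$
\begin{equation}\label{decomp}
\varphi=\sum_{\alpha\in A_i}\pm D_\alpha\otimes[s_\alpha]\quad\mbox{in }\Pic\ov\Sigma\otimes N(Z).
\end{equation}
Here $A_i$ is a finite $\Gamma_{K_i}$-set, and the signs, the very ample classes $D_\alpha$ and the elements $s_\alpha\in\mathcal S$ depend equivariantly on $\alpha$. After adding the conjugates of $u_0$ to both terms in Lemma \ref{semigroup} c), we may assume that the general
member of $s_\alpha$ is birational onto its image. For each $\Gamma_{K_i}$-orbit of negative terms, add to $\varphi$ the sum of the $D_\alpha\otimes[s_\alpha]$ over the induced $\Gamma$-set. In this way all signs in (\ref{decomp}) become positive, for all $i$.

For a component $\ell$ of a singular fibre of $\ov\Sigma$, set
$$s_i(\ell)=\sum_{\alpha\in A_i}(D_\alpha\cdot\ell)\,s_\alpha\in\mathcal S.$$
As $\gamma$ runs through the Galois group of $k(Z)$, the finitely many elements $\gamma s_i(\gamma^{-1}\ell)$ all have class $\varphi(\ell)$. By Lemma \ref{semigroup} b), they become equal after adding to $\varphi$ one more term
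$D\otimes[u]$ defined over $k$. We thus have elements $s(\ell)$, independent of $i$ and equivariant in $\ell$.

Let $\mathcal H$ be the scheme parameterizing a point $t\in\PP^1$ and a stable map $C\rightarrow\Sigma_t\times Z$ of genus $0$ without automorphisms, subject to the following conditions. The map $C\rightarrow\Sigma_t$ has degree $1$ and is an isomorphism near the
singular point of $\Sigma_t$ if there is one, and $T_Z$ is nef on each component of $C$. These maps are unobstructed, so $\mathcal H\rightarrow\PP^1$ is smooth.
For a singular fibre $\Sigma_\theta=\ell\cup\ell'$, consider the morphisms $\Sigma_\theta\rightarrow Z$ which send the node to $z_0$ and restrict to members of $s(\ell)$ and $s(\ell')$. They form an irreducible family, so they lie in one component
$\mathcal H_\theta^*$ of the fibre $\ov{\mathcal H}_\theta$. The union of the $\mathcal H_\theta^*$ is stable under $\Gamma$.

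Let $B_i$ be the variety over $K_i$ parameterizing a general point $z_0\in Z$ and, for all $\alpha\in A_i$, a general curve in $|D_\alpha|$ and a general member of $s_\alpha$.
A point of $B_i$ gives for general $t$ a comb in $\mathcal H_t$. Its handle is $\Sigma_t$, contracted to $z_0$, and at each point where the curve of index $\alpha$ meets $\Sigma_t$ we attach the chosen member of $s_\alpha$.
This defines a rational section of $\mathcal H\rightarrow\PP^1$. It is regular at each $\theta$, because the chosen curves meet $\Sigma_\theta$ transversally at distinct smooth points. Its value there lies in $\mathcal H_\theta^*$, as one sees by smoothing the
teeth while keeping the node at $z_0$.

It follows that all these sections and all the $\mathcal H_\theta^*$ lie in one component of $\ov{\mathcal H}$, which is defined over $k$. Let $\mathcal M\rightarrow\PP^1$ be a smooth projective compactification of it.
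Let $\mathcal M^0\subset\mathcal M$ be the open set obtained by keeping only $\mathcal H_\theta^*$ in the fibre over each $\theta$. After shrinking $B_i$, our sections give morphisms $\PP^1\times B_i\rightarrow\mathcal M^0$, hence a map
$$\eta:\Pi\rightarrow N(\mathcal M^0)\subset N(\mathcal M)$$
compatible with the projections to $\Z$. By Lemma \ref{family}, $\eta$ is elementary.

The variety $\mathcal Y^0=\mathcal M^0\times_{\PP^1}\Sigma$ is smooth. As $\mathcal M^0$ is smooth over the points $\theta$, with integral fibres there, the sequences (\ref{relpic}) for $\Sigma\rightarrow\PP^1$ and for $\mathcal Y^0\rightarrow\mathcal M^0$ coincide. So
$$N(\mathcal Y^0)=N(\Sigma)\times_\Z N(\mathcal M^0),$$
and $\eta$ induces $\psi:N(\Sigma)\times_\Z\Pi\rightarrow N(\mathcal Y^0)$. The evaluation map $ev:\mathcal Y^0\dashrightarrow Z$ is defined outside codimension $2$. Compactify its domain to a projective variety $\mathcal Y$ with
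morphisms to $\mathcal M$ and $Z$. The generic fibre of $\mathcal Y\rightarrow\mathcal M$ is a conic, split over $\ov k(\mathcal M)$ by Tsen's theorem. By Proposition \ref{lift}, $\psi$ is elementary as a map to $N(\mathcal Y)$, and hence so is $ev_*\psi$.

Now $\psi(\ell,0)$ is the class of the curve $\ell$ over a general point of $\mathcal H_\theta^*$, so $ev_*\psi(\ell,0)=[s(\ell)]=\varphi(\ell)$. The difference between $ev_*\psi$ and the map of the statement therefore factors through $\Pi$.
It is elementary by Proposition \ref{perm}. \cqfd

\section{Appendix}

We prove Lemma \ref{E8}. The dual of $H_1(G,\Lambda_1)$ classifies extensions of $G$-modules
$$0\rightarrow\Q/\Z\rightarrow \mathcal E\rightarrow\Lambda_1\rightarrow0.$$
So we are given an extension which has, for each $g\in G$, a $g$-equivariant splitting $t_g$. We must find a $G$-equivariant lift of $j:\Lambda\rightarrow\Lambda_1$ to $\mathcal E$. We omit $j$ from the notation, and begin with three observations.

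\medskip
1) A map from a permutation lattice to $\Lambda_1$ has an equivariant lift. Indeed, the obstruction for a basis vector is a character of its stabilizer, and $t_g$ shows that this character vanishes at $g$.

\medskip
2) Suppose $\mu\in\Lambda$ is sent to $-\mu$ by some $\sigma\in G$. By (H), $\mu=\epsilon-\sigma\epsilon$, with $\epsilon$ fixed by the stabilizer of $\mu$. By 1), any lift $\tilde\epsilon$ of $\epsilon$ is fixed by this stabilizer too.
Put $\tilde\mu=\tilde\epsilon-\sigma\tilde\epsilon$. Whenever a power of $g$ sends $\mu$ to $-\mu$, we have $t(\mu)=\tilde\mu$ for every $g$-equivariant splitting $t$. So $\tilde\mu$ is canonical, and $\mu\mapsto\tilde\mu$ commutes with $G$.
In particular, this map is an equivariant lift on any $G$-stable sublattice on which some element acts as $-1$.

\medskip
3) Let $R\subset\Lambda$ be a $G$-stable root sublattice of finite index, whose components are all of type $A_{p-1}$. The stabilizer of a component acts on it trivially, or through a group $\langle\sigma\rangle$ of order $p$.
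In the second case the component is isomorphic to $(1-\sigma)\Z[\sigma]$. So by (H), the map $R\rightarrow\Lambda_1$ factors through a permutation lattice $\Pi$. Let $s$ be an equivariant lift on $\Pi$, and let $\mathbb A$ be the set of lifts on
$\Lambda$ which agree with $s$ on $R$. It is a torsor under
$$U=\Hom(\Lambda/R,\Q/\Z).$$
The $g$-coinvariants of $\Pi$ are torsion-free, so the character $t_g-s$ of $\Pi$ comes from a $g$-invariant map $\Pi\rightarrow\Q$. Restrict this map to $R$, extend it to $\Lambda$, and subtract it from $t_g$.
We obtain a fixed point $t'_g\in\mathbb A$ of $g$, which still satisfies $t_g'(\mu)=\tilde\mu$ when a power of $g$ negates $\mu$.

It suffices to show that $G$ has a fixed point in $\mathbb A$. This is clear if $G$ acts on $U$ through a cyclic group, since an element acting trivially on $U$ and having a fixed point acts trivially on $\mathbb A$.
It also holds if $U$ is a permutation $\F_p$-module, by the argument of 1).

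\medskip
\noindent{\bf Case $p$ odd.} For $p=7$ the group $G$ is cyclic. For $p=5$ it is contained in the Weyl group of $R=2A_4$, which acts trivially on $U$.
For $p=3$ it normalizes $R=4A_2$, and its image modulo $W(R)$ has order at most $3$. So 3) applies. \cqfd

\noindent{\bf Case $p=2$.} By 2) we may assume $-1\notin G$. Let $\Lambda^\pm$ be the eigenlattices of a central involution of $G$. Both are $G$-stable and non-zero. Since an involution of $W(E_8)$ is a product of reflections in orthogonal roots, the roots of
$\Lambda^\pm$ form a system of full rank whose Weyl group contains $-1$. The one of smaller rank is thus of type $A_1$, $2A_1$, $3A_1$, $4A_1$ or $D_4$.

In the first three cases $G$ preserves a pair of roots; for $A_1$, this is because the orthogonal system $E_7$ has an odd number, $63$, of pairs $\pm r$.
In the fourth case, $R=\Lambda^+\oplus\Lambda^-$ is of type $8A_1$, and $\Lambda/R\cong(\Lambda^-)^*/\Lambda^-$ is a permutation $\F_2$-module. So 3) applies.

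There remains the case where both eigenlattices, now denoted $D^{1}$ and $D^{2}$, are of type $D_4$. The twelve pairs $\pm r$ of roots of $D^i$ fall into three frames of four orthogonal pairs, and $G$ stabilizes one frame.
It acts transitively on this frame, as it preserves no pair of roots.

Some element of $G$ acts as $-1$ on $D^i$. Indeed, if the image of $G$ in $\mathrm{Aut}\,D^i$ contains non-trivial sign changes of the frame, it contains a central one, and this is $-1$ by transitivity.
Otherwise the image is a transitive $2$-subgroup of $\mathfrak S_4$. It then has a central involution which, for suitable signs, exchanges $r_1$ with $r_2$ and $r_3$ with $r_4$. The roots of $D^i$ fixed by this involution are
$\pm\frac12(r_1+r_2\pm(r_3+r_4))$. They form a pair preserved by $G$, which is excluded.

Apply 3) to the lattice $R$ spanned by the two frames. By 2), the lift $s$ extends to the equivariant lift $\mu\mapsto\tilde\mu$ on each $D^i$. Let $\mathbb A_0\subset\mathbb A$ be the set of lifts which agree with these extensions.
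It is a $G$-stable torsor under
$$U_0=\Hom(\Lambda/(D^1\oplus D^2),\Q/\Z)\cong\F_2^2.$$
The four characters $x\mapsto\frac12\,r\cdot x$, with $r$ in the frame of $D^i$, form a coset $U_i$ of $U_0$ in $U$. Thus $\mathbb A$ is the union of the four $U_0$-torsors $\mathbb A_0+a_1U_1+a_2U_2$, with $a_i\in\F_2$.

Let $G^0$ be the kernel of the action on $U_0$. Either $G^0=G$, or $G^0$ has index $2$ and $U_0$ is induced from it. In both cases $H^1(G,U_0)$ injects into $\Hom(G^0,U_0)$. Let $\gamma,\,u_1,\,u_2:G^0\rightarrow U_0$ be the homomorphisms
by which $G^0$ translates $\mathbb A_0,\,U_1,\,U_2$. We have to show that $\gamma$ is a linear combination of $u_1$ and $u_2$. The fixed point $t'_g$ gives
\begin{equation}\label{local}
\gamma(g)=a_1(g)u_1(g)+a_2(g)u_2(g),
\end{equation}
where $a_i(g)=0$ exactly when $t'_g(\mu)=\tilde\mu$ on $D^i$.

\medskip
a) {\it One of the $u_i$, say $u_2$, is not surjective.} Then $G\neq G^0$, the group $G$ acts on $U_2$ through a cyclic group of order $4$, and the image of $u_2$ is generated by the invariant vector $u\in U_0$.
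Choose $g\notin G^0$ acting as a $4$-cycle on $U_1$. Then $(u_1,u_2)$ takes the value $(u,u)$ at $g^2$. If $u_1(h)\notin\langle u\rangle$ for some $h\in G^0$, it also takes the value $(u,0)$, at $hghg^{-1}$.
So the image of $(u_1,u_2)$ either has order $2$, or is the product of its two projections. In both cases (\ref{local}) gives the result, because a linear map for which every vector is an eigenvector is scalar.

\medskip
b) {\it Both $u_i$ are surjective.} Let $\delta_i(g)=\pm1$ be the determinant of $g\in G^0$ on $D^i$, and suppose $u_i(g)\neq0$, so that $g$ has two cycles of length $2$ on the frame.
If $\delta_i(g)=1$, then either $g^2=-1$ on $D^i$, or $g^2=1$ on $D^i$ and $g$ negates a root of $D^i$ outside $R$. In both cases $a_i(g)=0$.
If $\delta_i(g)=-1$, then $g^2$ negates the roots of one cycle and fixes those of the other. We then call $g$ {\it bad for} $i$.

No element $g$ is bad for both indices. Otherwise, as a group is not the union of two proper subgroups, we could choose $h\in G^0$ with $u_i(h)\notin\langle u_i(g)\rangle$ for $i=1,2$. This would give $g^2\cdot hg^2h^{-1}=-1$.

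By (\ref{local}), $G^0$ is therefore the union of the kernels of $\gamma$, $\gamma-u_1$ and $\gamma-u_2$. Suppose that all three are proper subgroups. They are then the inverse images of the three subgroups of order $2$ of a quotient $(\Z/2)^2$ of $G^0$,
and both $u_i$ induce isomorphisms from this quotient to $U_0$. Choose $g_i\in\Ker(\gamma-u_i)$ with $\gamma(g_i)\neq0$. Then $\gamma(g_1)$ is different from $0$ and from $u_2(g_1)$, so $g_1$ is bad for $1$.
It is not bad for $2$, and $u_2(g_1)\neq0$, so $\delta_2(g_1)=1$. The symmetric statements hold for $g_2$. Hence $g_1g_2$ is bad for both indices, a contradiction. So $\gamma$ is equal to $0$, $u_1$ or $u_2$. \cqfd

\begin{rema}\label{example}{\rm Here is the example announced in the introduction. Let $G\subset(\Z/3)^4$ be the subgroup $\sum g_i=0$, acting by rotations on $R=4A_2\subset\Lambda$.
The quotient $\Lambda/R\subset\F_3^4$ is a plane on which any two coordinates are independent; let $U$ be its dual. Each component of $R$ is split by a cyclic quotient of $G$.
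So a class in $H^1(G,\Hom(\Lambda,\Q/\Z))$ which vanishes on cyclic subgroups vanishes on $R$, and belongs to the cokernel of the injective map
$$\F_3^4\rightarrow\Hom(G,U),\qquad (a_i)\mapsto\big(g\mapsto(x\mapsto\textstyle\sum a_ig_ix_i)\big).$$
Conversely, every class in this cokernel vanishes on cyclic subgroups, since a non-zero element of $G$ has at least two non-zero coordinates. The cokernel is $(\Z/3)^2$.

By Hilbert's irreducibility theorem, $G$ occurs for a del Pezzo surface $X$ of degree $1$ over some number field, and $X$ is minimal because $\Lambda^G=0$.
After an extension linearly disjoint from the splitting field $L$, the archimedean places and the places of bad reduction split completely in $L$. Then all decomposition groups are cyclic, and all the groups $A_0(X_{k_v})$ vanish
(by \cite{ct} at the places of good reduction). Corollary \ref{coro} gives $A_0(X)\cong(\Z/3)^2$.}
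\end{rema}

\end{document}
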